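\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\ang}[1]{\langle#1\rangle}
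\newcommand{\tm}{t_{\mathrm{mix}}^{(N)}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Cutoff for asymmetric exclusion on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exclusion process on the two-dimensional torus of side length $N$, with arbitrary translation-invariant jump rates of finite range and a fixed density of particles. We determine its mixing time on the scale $N^2\log N$, and find that the answer depends on the arithmetic of the drift. If the drift vanishes or has a rational direction, there is cutoff at time $N^2\log N/(4\pi^2D_*)$, where $D_*$ is a diffusion coefficient transversal to the drift. If the direction is irrational, the mixing time is $o(N^2\log N)$. For the lattice gas driven along a coordinate axis, the constant is explicit and the cutoff window has size $O(N^2)$.
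\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{asymmetric simple exclusion process} is a basic model of a gas driven by an external field. Particles perform biased random walks on a lattice, and jumps to occupied sites are suppressed; see \cite{KL} for background. Its speed of convergence to equilibrium is well understood in one dimension. On higher-dimensional tori, the \emph{cutoff phenomenon} was recently established for symmetric rates \cite{Che,HKS}. In this paper, we treat general rates in two dimensions, where the process is not reversible and is known to be superdiffusive.

\subsection{The asymmetric exclusion process}

Let $p\colon\Z^2\to[0,\infty)$ have finite support which generates the group $\Z^2$, with $p(0)=0$. We write
\[
s(z)=\frac{p(z)+p(-z)}{2},\qquad a(z)=p(z)-p(-z),\qquad b=\sum_z z\,p(z),
\]
and call $b$ the \emph{drift}. Let $\T_N=(\Z/N\Z)^2$, and let $\Omega_N$ be the set of configurations $\eta\in\{0,1\}^{\T_N}$ with $m_N$ particles. We assume throughout that $\rho_N=m_N/N^2$ converges to some $\rho\in(0,1)$. The exclusion process on $\Omega_N$ has generator
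\[
Lf(\eta)=\sum_{x,z}p(z)\eta_x(1-\eta_{x+z})\nabla_{x,x+z}f(\eta),\qquad \nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta),
\]
where $\eta^{xy}$ is obtained by exchanging the values at $x$ and $y$. The chain is irreducible, and the uniform measure $\pi$ is stationary. We are interested in the \emph{mixing time}
\[
\tm(\varepsilon)=\inf\Big\{t\ge0\colon \max_{\eta\in\Omega_N}\|\P_\eta(\eta(t)\in\cdot)-\pi\|_{\mathrm{TV}}\le\varepsilon\Big\}.
\]
There is \emph{cutoff} if $\tm(\varepsilon)/\tm(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$.

The mixing time is governed by the density waves whose wave vector is orthogonal to the drift. We therefore set
\[
\cK=\{k\in\Z^2\setminus\{0\}\colon k\cdot b=0\},\qquad \sigma(k)=\frac12\sum_z s(z)(k\cdot z)^2 .
\]
The set $\cK$ is empty precisely when $b$ is nonzero and is not parallel to an integer vector. To each $k\in\cK$ we attach a diffusion coefficient $D(k)$, which depends only on $k$, $p$ and $\rho$. It is defined in \eqref{eq:D}. We record its basic properties here, and prove them in Section~\ref{sec:correctors}.

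\begin{lemma}\label{lem:D}
For every $k\in\cK$, we have $\sigma(k)\le D(k)<\infty$. Moreover, $D(k)=\sigma(k)$ if and only if $a(z)\,k\cdot z=0$ for all $z$.
\end{lemma}

Since $\sigma$ is positive definite, $D_*=\min_{k\in\cK}D(k)$ is attained and positive when $\cK\neq\emptyset$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\varepsilon\in(0,1)$. If $\cK\ne\emptyset$, then
\[
\lim_{N\to\infty}\frac{\tm(\varepsilon)}{N^2\log N}=\frac{1}{4\pi^2D_*}.
\]
In particular, the process exhibits cutoff. If $\cK=\emptyset$, then $\tm(\varepsilon)=o(N^2\log N)$.
\end{theorem}

When all of the asymmetry points along the drift, we also bound the cutoff window.

\begin{theorem}\label{thm:axis}
Suppose that $b\ne0$ and that $a$ is supported on the line $\R b$. Then $D_*=\min_{k\in\cK}\sigma(k)$, and for every $\varepsilon\in(0,1)$,
\[
\tm(\varepsilon)=\frac{N^2\log N}{4\pi^2D_*}+O(N^2).
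\]
\end{theorem}

\subsection{Examples}

We describe the results for two nearest-neighbour models.

\begin{example}[Drive along an axis]
Let $p(e_1)\ne p(-e_1)$ and $p(e_2)=p(-e_2)=r>0$. This family contains the model of \cite{LQSY}. Theorem~\ref{thm:axis} gives cutoff at time $N^2\log N/(4\pi^2r)$, with a window of size $O(N^2)$. The horizontal rates do not enter, however small they are. For symmetric horizontal rates $r'<r$, in contrast, Theorem~\ref{thm:main} gives the larger time $N^2\log N/(4\pi^2r')$.
\end{example}

\begin{example}[Jumps up and to the right]
Let $p(e_1)=1$ and $p(e_2)=c>0$, with no other jumps. There is cutoff at a time of order $N^2\log N$ when $c$ is rational, while the mixing time is of smaller order when $c$ is irrational. For $c=1$, the minimising wave vectors are $\pm(1,-1)$, and Lemma~\ref{lem:D} gives $D_*>1$.
\end{example}

\subsection{Related work on mixing times}

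For symmetric rates, the order of the mixing time on tori was found by Lee and Yau~\cite{LeeYau} and Morris~\cite{Mor}. Lacoin~\cite{Lac} determined the cutoff profile on the circle. In higher dimensions, Chen~\cite{Che} obtained cutoff with a Gaussian profile, and Hermon, Kozma and Salez~\cite{HKS} proved cutoff on a large class of graphs. For $a=0$, Theorem~\ref{thm:main} agrees with these results.

For asymmetric rates, Labb\'e and Lacoin~\cite{LL} proved cutoff on the segment. Schmid and Sly~\cite{SS} showed that the totally asymmetric process on the circle mixes in time of order $N^{3/2}$ at positive density, without cutoff. These proofs use one-dimensional structure; see \cite{Lac2} for a survey of the one-dimensional theory. In two dimensions, the logarithmic Sobolev inequality gives the bound $O(N^2\log N)$ for all $p$. To our knowledge, the first-order asymptotics were not known for any asymmetric $p$.

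\subsection{Related work on diffusion coefficients}

Van Beijeren, Kutner and Spohn~\cite{BKS} predicted that the diffusivity along the drift diverges like $(\log t)^{2/3}$ in two dimensions. Divergence was proved by Landim, Quastel, Salmhofer and Yau~\cite{LQSY}, and the exponent was identified by Yau~\cite{Yau}. See also the recent superdiffusive invariance principle of Moulard~\cite{Mou}.

Finite diffusion coefficients are usually constructed by Varadhan's non-gradient method~\cite{Var}, in which the current is approximated by the generator applied to a local function. We call such a function a \emph{corrector}. Correctors were found for mean-zero rates~\cite{Kom}, and for all rates in dimension at least three~\cite{EMY,LY}. We need them in dimension two, and we give a self-contained construction in Section~\ref{sec:correctors}.

\subsection{Proof strategy}

We follow the relative entropy $H$ of the law of the process, which starts at order $N^2$. Once $H$ is bounded, the logarithmic Sobolev inequality makes it small in time $O(N^2)$. The task is to find the exact rate at which $H$ decays before that.

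We first bound $H$ by finitely many Fourier modes of the density, plus an arbitrarily small multiple of the rescaled Dirichlet form. To do so, we divide the torus into finitely many blocks, as in the two-scale approach of \cite{GOVW}. The block counts lie in a lattice of fixed dimension, and in equilibrium they concentrate on a \emph{centre} of diameter of order $N$. We control their law there by a lattice Sobolev inequality. Goenka, Hermon and Schmid~\cite{GHS} use the geometry of such a centre, through its spectral profile, to bound the density of non-reversible urn chains, and our step is an entropy version of their technique.

We then control the modes using correctors. A mode $k\in\cK$ relaxes at rate $4\pi^2D(k)/N^2$. For a mode $k\notin\cK$, the recurrence of $\Z^2$ provides a corrector showing that the mode relaxes faster than any diffusive rate. We combine these estimates into a modified entropy, as in the theory of hypocoercivity~\cite{Vil}.

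For the lower bound, there is in general no explicit eigenfunction to which Wilson's method~\cite{Wil} could be applied. Instead, we show that our differential inequalities survive conditioning on any event of positive probability at the final time. This turns a lower bound on a second moment into a statement which holds with high probability.

\subsection{Open problems}

When $\cK=\emptyset$, Theorem~\ref{thm:main} gives only an upper bound.

\begin{question}
What is the order of the mixing time when the direction of $b$ is irrational? Is it $o(N^2)$ for almost every direction?
\end{question}

\begin{question}
Is the cutoff window of order $N^2$ whenever $\cK\ne\emptyset$, and is the limit profile Gaussian?
\end{question}

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects functional inequalities and a lemma on conditioned chains. The correctors are constructed in Section~\ref{sec:correctors}. Section~\ref{sec:fields} contains moment bounds for sums of local functions. We bound the entropy by Fourier modes in Section~\ref{sec:centre}, and study the evolution of these modes in Section~\ref{sec:modes}. Both theorems are proved in Section~\ref{sec:conclusion}.

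\subsection{Notation}

We write $\pi[f]$ for the expectation of $f$ under $\pi$. The constants $c_0,C_0>0$ depend only on $p$ and $\rho$. The constants $c,C>0$ may also depend on parameters that have already been fixed, but never on $N$ or on the probability measure under consideration. Constants may change from line to line. Statements on the torus hold for all sufficiently large $N$. We fix $r_0$ with $|z|_1\le r_0$ on the support of $s$.

\section{Preliminaries on Markov chains}\label{sec:prelim}

Summing over unordered pairs, we can write the generator as
\begin{equation}\label{eq:L}
Lf=\sum_{\{x,y\}}c_{xy}\nabla_{xy}f,\qquad c_{xy}(\eta)=s(y-x)+\tfrac12a(y-x)(\eta_x-\eta_y).
\end{equation}
For a probability measure $\mu=f\pi$ on $\Omega_N$, let $\E$ denote its expectation, and set
\[
H=\pi[f\log f],\qquad \cD=N^2\sum_e\pi\big[(\nabla_e\sqrt f)^2\big],
\]
where $e$ runs over the nearest-neighbour edges of $\T_N$. Note that $H\le N^2$. We will use the \emph{entropy inequality} $\E[X]\le H+\log\pi[\e^X]$.

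\subsection{Functional inequalities}

Let $Q$ be a rectangle with side lengths between $l/2$ and $l$, and let $\pi_{Q,n}$ be uniform on the configurations in $Q$ with $n$ particles. Writing a transposition as a product of adjacent transpositions along a path with one turn gives
\begin{equation}\label{eq:paths}
\sum_{x,y\in Q}\pi_{Q,n}\big[(\nabla_{xy}\varphi)^2\big]\le C_0l^4\sum_{e\subset Q}\pi_{Q,n}\big[(\nabla_e\varphi)^2\big].
\end{equation}
Lee and Yau~\cite{LeeYau} proved that, with a universal constant $C$,
\[
\Ent_{\pi_{Q,n}}(\varphi^2)\le \frac{C}{|Q|}\log\Big(\frac{|Q|^2}{n(|Q|-n)}\Big)\sum_{x,y\in Q}\pi_{Q,n}\big[(\nabla_{xy}\varphi)^2\big].
\]
Put $\rho_0=\min\{\rho,1-\rho\}/2$. Whenever $|n/|Q|-\rho|\le\rho_0$, the two bounds yield
\begin{equation}\label{eq:blockLSI}
\Ent_{\pi_{Q,n}}(\varphi^2)\le C_0l^2\sum_{e\subset Q}\pi_{Q,n}\big[(\nabla_e\varphi)^2\big].
\end{equation}
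Since the support of $s$ generates $\Z^2$, each adjacent transposition is a product of boundedly many transpositions $(x\,y)$ with $s(y-x)>0$. Together with \eqref{eq:blockLSI} for the whole torus, this gives
\begin{equation}\label{eq:LSI}
H\le C_0\cD,\qquad N^2\sum_{\{x,y\}}\pi\big[c_{xy}(\nabla_{xy}\sqrt f)^2\big]\ge c_0\cD .
\end{equation}

For fixed $\alpha>0$, we call $\mu$ \emph{$\alpha$-tame} if $\|f\|_{L^2(\pi)}\le\exp(N^{2-\alpha})$. We call an event \emph{negligible} if its $\pi$-probability is at most $\e^{-cN^2}$. By the Cauchy--Schwarz inequality, negligible events have probability at most $\e^{-cN^2/3}$ under a tame measure.

\begin{lemma}\label{lem:tame}
For every $\theta>0$, there is $\alpha>0$ such that the law of $\eta(t)$ is $\alpha$-tame for all initial states and all $t\ge\theta N^2\log N$.
\end{lemma}

\begin{proof}
For a finite chain with logarithmic Sobolev constant $\alpha_{\mathrm{LS}}$, reversible or not, the semigroup at time $t$ is a contraction from $L^2$ to $L^q$, where $q=1+\e^{2\alpha_{\mathrm{LS}}t}$; see \cite[Theorem~3.5]{DSC}. By \eqref{eq:LSI}, we have $\alpha_{\mathrm{LS}}\ge c_0N^{-2}$. By duality, the density $f_t$ at time $t$ satisfies $\|f_t\|_2\le\|f_0\|_{q/(q-1)}\le2^{N^2/q}$.
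\end{proof}

We also use the following standard facts about a function $\varphi$ on $\Z^d$ with finite energy $\mathsf E=\sum_{x\sim y}(\varphi(x)-\varphi(y))^2$. Their constants depend only on $d$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $d=2$ and $\varphi$ is supported in a box of side $R\ge2$, then $\sum\varphi^2\le CR^2\mathsf E$, the sum of $\varphi^2$ over any row or column is at most $CR\,\mathsf E$, and $\max\varphi^2\le C\mathsf E\log R$.
\item\label{S2} If $d=2$, the annulus $\{R/8\le|z|_1\le16R\}$ satisfies the Poincar\'e inequality with constant $CR^2$, for all large $R$.
\item\label{S3} If $d\ge3$, there is a constant $\bar\varphi$ such that $\sum_y(\varphi(y)-\bar\varphi)^2/(1+|y|^2)\le C\mathsf E$. If $\varphi$ is finitely supported, then $\bar\varphi=0$ and $\|\varphi\|^2_{2d/(d-2)}\le C\mathsf E$.
\end{enumerate}

\subsection{Conditioned chains}\label{sec:conditioned}

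Consider the chain with generator $N^2L$ and an arbitrary initial law. Fix a time $t_*$ and a nonempty set $B\subseteq\Omega_N$, and condition on $\{\eta(t_*)\in B\}$. Let $\mu_t=f_t\pi$ be the conditional law at time $t$, and evaluate $\E$, $H$ and $\cD$ with respect to $\mu_t$. Primes denote time derivatives.

\begin{lemma}\label{lem:conditioned}
There is a function $I\ge0$ on $(0,t_*)$ with $\int_0^{t_*}I\,\mathrm dt\le-\log\P(\eta(t_*)\in B)$ such that
\begin{equation}\label{eq:Hprime}
H'\le-c_0\cD+2I .
\end{equation}
Moreover, if $F\colon\Omega_N\to\R$ and $\epsilon>0$ satisfy $\epsilon|\nabla_{xy}F|\le1$ whenever $s(y-x)>0$, then
\begin{equation}\label{eq:Fprime}
\big|(\E F)'-N^2\E[LF]\big|\le\epsilon^{-1}I+\epsilon N^2\,\E\sum_{\{x,y\}}c_{xy}(\nabla_{xy}F)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h_t(\eta)=\P(\eta(t_*)\in B\mid\eta(t)=\eta)$. The conditioned process is Markov with rates $N^2c_{xy}r_{xy}$, where $r_{xy}=h_t(\eta^{xy})/h_t(\eta)$. Put $\Lambda(r)=r\log r-r+1$ and $I=N^2\E\sum c_{xy}\Lambda(r_{xy})$. The backward equation for $h_t$ gives $I=(\E\log h_t)'$. We have $\E\log h_t\le0$, while $\E\log h_0\ge\log\P(\eta(t_*)\in B)$ by Jensen's inequality. This bounds the integral of $I$.

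Recall Young's inequality $ru\le\Lambda(r)+\e^u-1$. Applying it with $u=\frac12\nabla_{xy}\log f_t$ gives
\[
H'=N^2\E\sum c_{xy}r_{xy}\nabla_{xy}\log f_t\le2I+2N^2\pi\big[\sqrt{f_t}\,L\sqrt{f_t}\big].
\]
The last term equals $-N^2\sum\pi[c_{xy}(\nabla_{xy}\sqrt{f_t})^2]$ by stationarity, so \eqref{eq:Hprime} follows from \eqref{eq:LSI}. Young's inequality also gives $(r-1)u\le\Lambda(r)+u^2$ for $|u|\le1$. Taking $u=\pm\epsilon\nabla_{xy}F$ proves \eqref{eq:Fprime}.
\end{proof}

\section{Construction of correctors}\label{sec:correctors}

In this section, we work on $\Z^2$ at density $\rho$. We use the duality calculus of \cite{LY,LQSY}.

\subsection{The generator on shapes}

Put $\chi=\rho(1-\rho)$, $\xi_x=(\eta_x-\rho)/\sqrt\chi$ and $\xi_A=\prod_{x\in A}\xi_x$ for finite sets $A$. These monomials are orthonormal under the Bernoulli product measure $\nu$ of density $\rho$. Let $\tau_x$ be the shift with $\tau_x\xi_A=\xi_{A+x}$, and let $A^{xy}$ be the image of $A$ under the transposition $(x\,y)$. We have
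\[
\xi_x^2=1+(1-2\rho)\chi^{-1/2}\xi_x,\qquad\sum_{x\in A,\,y\notin A}a(y-x)=0 .
\]
With $q=s-(\frac12-\rho)a$, these identities and \eqref{eq:L} give
\begin{equation}\label{eq:dual}
L\xi_A=\sum_{x\in A,\,y\notin A}\Big(q(y-x)(\xi_{A^{xy}}-\xi_A)+\sqrt\chi\,a(y-x)(\xi_{A\cup y}-\xi_{A\setminus x})\Big).
\end{equation}

A \emph{shape} of \emph{degree} $n$ is a translation class $[A]$ of $n$-element subsets of $\Z^2$. Let $\cS_n$ be the set of these shapes, and $\cS=\bigcup_{n\ge2}\cS_n$. We identify functions on $\cS$ with translation-invariant functions of sets. We write $F_n$ for the restriction of $F$ to $\cS_n$, and $\ang{u,F}=\sum_{[A]\in\cS}u(A)F(A)$.

For a polynomial $h=\sum h_A\xi_A$, let $[h]$ be the function on $\cS$ obtained by summing $h_A$ over each translation class. We call $h$ \emph{nonlinear} if all its monomials have degree at least two. Since $L$ commutes with shifts, the relation $\fL[g]=[Lg]$ for nonlinear $g$ defines an operator $\fL$ on finitely supported functions on $\cS$. By \eqref{eq:dual},
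\begin{equation}\label{eq:form}
\ang{\fL u,F}=-\cE_s(u,F)-(\tfrac12-\rho)B_0(u,F)+\sqrt\chi\,\big(B_+(u,F)-B_+(F,u)\big),
\end{equation}
where
\begin{align*}
\cE_s(u,F)&=\frac12\sum_{[A]}\sum_{x\in A,\,y\notin A}s(y-x)\big(u(A^{xy})-u(A)\big)\big(F(A^{xy})-F(A)\big),\\
B_0(u,F)&=\sum_{[A]}\sum_{x\in A,\,y\notin A}a(y-x)\,u(A)F(A^{xy}),\\
B_+(u,F)&=\sum_{[A]\colon|A|\ge3}\ \sum_{x,y\in A}a(y-x)\,u(A\setminus y)F(A).
\end{align*}
The form $B_0$ is antisymmetric, so $\ang{\fL u,u}=-\cE_s(u,u)$. Also, \eqref{eq:form} does not change when a constant is added to some $F_n$. Equivalently, $\fL u$ is \emph{neutral}, by which we mean that it is finitely supported and sums to zero on each $\cS_n$.

We make $\cS$ into a graph. For each $i\in\{1,2\}$ and each nonempty finite $B\subset\Z^2\setminus\{0,e_i\}$, there is an edge $(i,B)$ joining $[B\cup0]$ to $[B\cup e_i]$. The components are the sets $\cS_n$, and a vertex of $\cS_n$ meets at most $4n$ edges. The \emph{energy} of $F$ is
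\[
\cE(F)=\sum_{(i,B)}\big(F(B\cup0)-F(B\cup e_i)\big)^2 .
\]
For a general $z$, the analogous sum is
\[
\cE^z(F)=\sum_{B\not\ni0,z}\big(F(B\cup0)-F(B\cup z)\big)^2=\frac12\sum_{|A|\ge2}\big(F(A^{0z})-F(A)\big)^2 .
\]
Factorising transpositions shows that $\cE^z\le C_0\cE$ for $|z|_1\le r_0$, and that $c_0\cE(F)\le\cE_s(F,F)\le C_0\cE(F)$. These constants do not depend on the degree.

A \emph{flow} is a finitely supported function $\vartheta$ on the edges. Its divergence is defined by
\[
\ang{\dv\vartheta,F}=\sum_{(i,B)}\vartheta(i,B)\big(F(B\cup0)-F(B\cup e_i)\big).
\]
Every neutral $h$ is a divergence, and we set
\begin{equation}\label{eq:Hminus}
\|h\|_{-1}=\inf\{\|\vartheta\|_2\colon\dv\vartheta=h\}=\sup\{\ang{h,F}\colon\cE(F)\le1\}.
\end{equation}
The two expressions agree because the orthogonal complement in $\ell^2$ of the divergence-free flows consists of the gradients of finite-energy functions.

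The nonlinear part of the current in direction $k$ is
\[
w_k=\frac{\sqrt\chi}{2}\sum_za(z)(k\cdot z)\,\xi_0\xi_z .
\]
We also write $w_k$ for $[w_k]$. Its value at $[\{0,z\}]$ is $\sqrt\chi\,a(z)\,k\cdot z$, and its total sum is $\sqrt\chi\,k\cdot b$. The goal of this section is the following result.

\begin{proposition}\label{pro:correctors}
Let $k\in\Z^2\setminus\{0\}$. There are finitely supported functions $u_1,u_2,\dots$ on $\cS$ such that
\begin{enumerate}[label=(\alph*)]
\item if $k\in\cK$, then $\|\fL u_j-w_k\|_{-1}\to0$;
\item if $k\notin\cK$, then $\|\fL u_j\|_{-1}\to0$ and $\ang{w_k,u_j}=1$ for all $j$.
\end{enumerate}
\end{proposition}

For $k\in\cK$, we take a sequence as in part (a) and define
\begin{equation}\label{eq:D}
D(k)=\sigma(k)-\lim_{j\to\infty}\ang{w_k,u_j}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:D}, assuming Proposition~\ref{pro:correctors}]
From $\cE_s(u,u)=-\ang{\fL u,u}$ we get $\cE(u)^{1/2}\le C_0\|\fL u\|_{-1}$. Hence $(u_j)$ is a Cauchy sequence in energy. As $w_k$ is neutral, the limit in \eqref{eq:D} exists and does not depend on the sequence. Moreover, $D(k)-\sigma(k)=\lim\cE_s(u_j,u_j)\ge0$.

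If $w_k=0$, we may take $u_j=0$. Conversely, suppose that $\cE(u_j)\to0$, and let $F$ be finitely supported. Then $\ang{\fL u_j,F}=\ang{\fL^*F,u_j}$, where $\fL^*$ is obtained by replacing $a$ with $-a$. This tends to $0$ since $\fL^*F$ is neutral. Hence $w_k=0$.
\end{proof}

\subsection{Inequalities which are uniform in the degree}

Let $W(A)$ be the sum of the two side lengths of the smallest rectangle containing $A$. Let $P(A)$ count the pairs $\{x,y\}\subseteq A$ with $|x-y|_1\le r_0$. Let $T(A)$ count the pairs with $|x_i-y_i|\le2r_0$ for some $i\in\{1,2\}$.

\begin{lemma}\label{lem:uniform}
Let $n\ge2$ and $R\ge2$.
\begin{enumerate}[label=(\alph*)]
\item If $u$ is a function on $\cS_n$ supported on $\{W\le8R\}$, then
\[
n\sum u^2\le C_0R^2\cE(u),\qquad\sum Tu^2\le C_0nR\,\cE(u),\qquad\sum Pu^2\le C_0n\,\cE(u)\log R .
\]
\item If $n\ge3$ and $F$ is a function on $\cS_n$ with finite energy, then there is a constant $\bar F$ with $n\sum(F-\bar F)^2/W^2\le C_0\cE(F)$.
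\end{enumerate}
\end{lemma}

\begin{proof}
We project onto two or three points, as in \cite[Section~4]{LQSY}. For finitely supported $u$ on $\cS_n$ and $|B|=j$, let $\varrho_j(B)=(\sum_{A\supseteq B}u(A)^2)^{1/2}$. The transposition $(0\,e_i)$ maps the sets containing $B'\cup0$ bijectively to those containing $B'\cup e_i$. The triangle inequality in $\ell^2$ therefore gives
\[
\big(\varrho_j(B'\cup0)-\varrho_j(B'\cup e_i)\big)^2\le\sum_{B\supseteq B',\ B\not\ni0,e_i}\big(u(B\cup0)-u(B\cup e_i)\big)^2 .
\]
Summing over $B'$ and $i$, we obtain the first of the two relations
\begin{equation}\label{eq:project}
\cE(\varrho_j)\le\binom{n-1}{j-1}\cE(u),\qquad\sum_{\cS_j}V\varrho_j^2=\sum_{[A]}u(A)^2\sum_{B\subseteq A,\,|B|=j}V(B).
\end{equation}
The second holds for every function $V$ on $\cS_j$, by exchanging the sums.

For (a), view $\varrho_2$ as an even function on $\Z^2\setminus\{0\}$. Then $\cE(\varrho_2)$ is its usual energy. Setting $\varrho_2(0)=\varrho_2(e_1)$ increases the energy by at most a constant factor. The three bounds now follow from \ref{S1} and \eqref{eq:project}.

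For (b), define $\iota\colon(\Z^2)^{n-1}\to\cS_n$ by $\iota(y)=[\{0\}\cup\{ny_j+je_1\colon1\le j<n\}]$. With constants depending on $n$, this map is Lipschitz and boundedly many-to-one, every shape lies within bounded distance of its image, and $W(\iota(y))$ is comparable to $1+|y|$. Applying \ref{S3} to $F\circ\iota$ gives $\bar F$ with
\begin{equation}\label{eq:weakHardy}
\sum(F-\bar F)^2/W^2\le C(n)\,\cE(F),
\end{equation}
where $\bar F=0$ if $F$ is finitely supported. For finitely supported $u$ on $\cS_n$, we apply \eqref{eq:weakHardy} in degree $3$ to $\varrho_3$. By \eqref{eq:project},
\[
\binom n3\sum u^2/W^2\le\sum\varrho_3^2/W^2\le C_0\binom{n-1}{2}\cE(u).
\]
This is (b) for finitely supported functions. In general, take $u=\phi(W/R)(F-\bar F)$, where $\phi$ is a smooth cutoff function equal to $1$ on $[0,1]$. Then $\cE(u)\le2\cE(F)+Cn\sum_{W\ge R/2}(F-\bar F)^2/W^2$. The last term vanishes as $R\to\infty$, by \eqref{eq:weakHardy}.
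\end{proof}

By the antisymmetry of $a$,
\begin{equation}\label{eq:Bgrad}
B_+(u,v)=\frac12\sum_{[A]}v(A)\sum_{x,y\in A}a(y-x)\big(u(A\setminus y)-u(A\setminus x)\big).
\end{equation}
If $v$ is supported on $\{W\le8R\}$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:uniform}(a) give
\begin{equation}\label{eq:Bplus}
|B_+(u_n,v_{n+1})|\le C_0\big(n\,\cE(u_n)\,\cE(v_{n+1})\log R\big)^{1/2}.
\end{equation}

We now localise on dyadic scales. Let $\ell\ge\ell_0$, where $\ell_0$ is a large constant, and put $R=2^\ell$. Fix smooth functions $\phi,\tilde\phi$ with values in $[0,1]$, such that $\phi=1$ on $[0,1]$, $\phi=0$ on $[2,\infty)$, $\tilde\phi=1$ on $[\frac12,4]$, and $\tilde\phi=0$ outside $[\frac14,8]$. Set $\zeta_\ell=\phi(W/R)$ and $\tilde\zeta_\ell=\tilde\phi(W/R)$.

Given $F$ with $\cE(F)<\infty$, we define $F^\ell$ by subtracting a constant in each degree. In degree $n\ge3$, we subtract the constant from Lemma~\ref{lem:uniform}(b). In degree $2$, we subtract the average of $F_2$ over the annulus in \ref{S2}. Put $\mathsf e_\ell(F)=\cE(\tilde\zeta_\ell F^\ell)$.

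Both cutoff functions change by at most $C_0/R$ along an edge. Hence $\cE(\tilde\zeta_\ell F^\ell_n)$ is at most twice the energy of $F_n$ on $\{R/8\le W\le16R\}$, plus $C_0nR^{-2}$ times the sum of $(F_n^\ell)^2$ over this set. A similar bound holds for $\zeta_\ell$. These sets have bounded overlap as $\ell$ varies, so Lemma~\ref{lem:uniform}(b) and \ref{S2} give
\begin{equation}\label{eq:dyadic}
\sum_{\ell\ge\ell_0}\mathsf e_\ell(F)\le C_0\cE(F),\qquad\cE(\zeta_\ell F^\ell_n)\le C_0\cE(F_n)\quad\text{for }n\ge3 .
\end{equation}

\begin{lemma}\label{lem:commutator}
Let $\omega\colon\cS\to[0,1]$ depend only on the degree and vanish in degrees above $2\ell$. Then
\[
\big|\ang{\fL(\omega\zeta_\ell^2F^\ell),F^\ell}-\ang{\fL(\omega\zeta_\ell F^\ell),\zeta_\ell F^\ell}\big|\le C_0\,\ell\,\mathsf e_\ell(F).
\]
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_\ell$ and $v=\tilde\zeta_\ell F^\ell$. By \eqref{eq:form}, the difference is a sum of terms
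\[
\big(\zeta(A)-\zeta(A')\big)\,\omega(A)\zeta(A)\,F^\ell(A)F^\ell(A')
\]
with bounded coefficients. Here $A'$ is obtained from $A$ by moving a point by at most $r_0$, or by adding or removing a point within distance $r_0$ of another point. In all cases, $|W(A)-W(A')|\le C_0$. Thus $|\zeta(A)-\zeta(A')|\le C_0/R$, and we may replace $F^\ell$ by $v$ in every nonzero term.

The terms connecting the degrees $n$ and $n+1$ vanish unless $n\le2\ell$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:uniform}(a), they contribute at most
\[
\frac{C_0}{R}\Big(n\sum v_n^2\Big)^{1/2}\Big(\sum Pv_{n+1}^2\Big)^{1/2}\le C_0\,\ell\,\big(\cE(v_n)\cE(v_{n+1})\big)^{1/2}.
\]

Now consider the terms within degree $n\le2\ell$. Replacing $v(A')$ by $v(A)$ costs at most
\[
C_0R^{-1}\Big(n\sum v_n^2\Big)^{1/2}\cE(v_n)^{1/2}\le C_0\cE(v_n).
\]
What remains is $\sum_{\cS_n}\omega\zeta v^2\Delta$, where
\[
\Delta(A)=\sum_{x\in A,\,y\notin A}q(y-x)\big(\zeta(A)-\zeta(A^{xy})\big).
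\]
We claim that $|\Delta|\le C_0(R^{-2}+T/R)$. Only points within distance $r_0$ of the boundary of the bounding rectangle can change $W$, and there are at most $4+4T(A)$ of them. This proves the claim if $T(A)\ge1$.

If $T(A)=0$, no move is blocked. Moving $x$ by $z$ then changes $W$ by $\sum_i\epsilon_i(x)z_i$, where $\epsilon_i(x)$ equals $1$ if $x$ has the largest $i$th coordinate in $A$, $-1$ if it has the smallest, and $0$ otherwise. Since $\sum_x\epsilon_i(x)=0$, the first-order terms in the Taylor expansion of $\phi$ cancel, and the claim follows.

By Lemma~\ref{lem:uniform}(a), the remaining sum is at most $C_0n\,\cE(v_n)$. Summing over $n\le2\ell$ finishes the proof.
\end{proof}

\subsection{A Liouville property}

In higher dimensions, the next statement is obtained by truncating in the degree; see \cite{LY,SVY}. The logarithm in \eqref{eq:Bplus} forces us to truncate in space as well, at a scale tied to the degree.

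\begin{lemma}\label{lem:Liouville}
Suppose that $\cE(F)<\infty$ and that $\ang{\fL u,F}=0$ for all finitely supported $u$. Then $\cE(F)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:dyadic}, we can let $\ell\to\infty$ along a sequence on which $\ell\,\mathsf e_\ell(F)\to0$. Let $\omega(n)$ equal $1$ for $n\le\ell$, equal $0$ for $n\ge2\ell$, and be linear in between. Put $h=\zeta_\ell F^\ell$. The hypothesis applied to $u=\omega\zeta_\ell h$, together with Lemma~\ref{lem:commutator}, gives $\ang{\fL(\omega h),h}\to0$. On the other hand, \eqref{eq:form} gives
\[
\ang{\fL(\omega h),h}=-\sum_n\omega(n)\cE_s(h_n,h_n)+\sqrt\chi\sum_{\ell\le n<2\ell}\ell^{-1}B_+(h_n,h_{n+1}).
\]
By \eqref{eq:Bplus} and \eqref{eq:dyadic}, the last sum is at most $C_0\sum_{n\ge\ell}\cE(F_n)$ in absolute value, which tends to $0$. Hence $\sum_{n\le\ell}\cE(h_n)\to0$. On any fixed edge, the gradient of $h$ equals that of $F$ for large $\ell$. The gradient of $F$ therefore vanishes.
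\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:correctors}]
Every linear functional on the space of neutral functions has the form $h\mapsto\ang{h,F}$. If it is bounded for $\|\cdot\|_{-1}$, then testing on divergences of flows shows that $\cE(F)<\infty$. By Lemma~\ref{lem:Liouville} and the Hahn--Banach theorem, the range of $\fL$ is dense in this space. Since $w_k$ is neutral for $k\in\cK$, part (a) follows.

For part (b), let $z_\ell$ equal $\zeta_\ell$ on $\cS_2$ and $0$ elsewhere. Then $\cE(z_\ell)\le C_0$ and $\ang{w_k,z_\ell}=\sqrt\chi\,k\cdot b\ne0$. The form $B_0$ vanishes in degree $2$, since moving one point of a pair by $z$ gives the same shape as moving the other by $-z$. Hence, for $F$ of finite energy,
\[
\ang{\fL z_\ell,F}=-\cE_s(z_\ell,F^\ell)+\sqrt\chi\,B_+(z_\ell,F^\ell).
\]
By \eqref{eq:Bgrad}, both terms involve only increments of $z_\ell$, so we may replace $F^\ell$ by $\tilde\zeta_\ell F^\ell$. Now \eqref{eq:Bplus} gives $|\ang{\fL z_\ell,F}|\le C_0(\ell\,\mathsf e_\ell(F))^{1/2}$.

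Let $S_j=\sum_{\ell=\ell_0}^{\ell_0+j}\ell^{-1}$ and $u_j=(\sqrt\chi\,k\cdot b\,S_j)^{-1}\sum_{\ell=\ell_0}^{\ell_0+j}\ell^{-1}z_\ell$. Then $\ang{w_k,u_j}=1$. The Cauchy--Schwarz inequality, \eqref{eq:dyadic} and \eqref{eq:Hminus} give $\|\fL u_j\|_{-1}\le CS_j^{-1/2}\to0$.
\end{proof}

\section{Moment bounds for local functions}\label{sec:fields}

We return to the torus. From now on, $\chi$, $\xi$, $\nu$ and $w_k$ are defined using the density $\rho_N$. A \emph{local polynomial} is a linear combination of monomials $\xi_A$ over a fixed finite family of nonempty sets. Its coefficients may be complex and may depend on $N$, but they are bounded. Given weights $(\psi_x)_{x\in\T_N}$ which are bounded uniformly in $x$ and $N$, we write
\[
X(h,\psi)=\frac1N\sum_{x\in\T_N}\psi_x\,\tau_xh .
\]
In Sections~\ref{sec:fields} and~\ref{sec:centre}, we fix $\alpha>0$ and assume that $\mu$ is $\alpha$-tame.

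\begin{lemma}\label{lem:moment}
Let $A_1,\dots,A_M$ be nonempty sets, no two of which are translates of each other, and let $h=M^{-1}\sum_j\xi_{A_j}$. Suppose that $N^{-2}\sum_x|\psi_x|^2\le v$ for some fixed $v>0$. Then the event $\{|X(h,\psi)|>\delta N\}$ is negligible for every $\delta>0$, and
\[
\E|X(h,\psi)|^2\le C_0\frac vM(H+1).
\]
\end{lemma}

\begin{proof}
We may assume that $\psi$ is real. Let $l$ be a constant which is large compared with the diameter of $\{0\}\cup\bigcup_jA_j$. Divide $\Z/N\Z$ into an even number of intervals of length $l$ or $l+1$. This divides $\T_N$ into rectangles, which we sort into four families by the parities of their two indices. It suffices to treat the part $X'$ of the sum which comes from one family.

Under $\nu$, the variable $X'$ is a sum of independent centred terms, one for each rectangle, each bounded by $C/N$. Its variance is at most $v/M$ by orthonormality. Furthermore, $X'$ depends on at most $N^2/2$ sites. By Stirling's formula, the marginal of $\pi$ on these sites has density at most $C_0$ with respect to $\nu$. Bernstein's inequality thus gives
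\[
\pi(|X'|>t)\le C_0\exp\Big(-\frac{t^2}{2v/M+Ct/N}\Big).
\]
This proves the first claim. For a small fixed $\delta$, it also shows that $\exp\big(MX'^2\mathbf 1_{\{|X'|\le\delta N\}}/(8v)\big)$ has $\pi$-expectation at most $C_0$. The second claim follows from the entropy inequality, since the negligible event $\{|X'|>\delta N\}$ contributes $o(1)$.
\end{proof}

Taking $M=1$ and using linearity, we see that for every local polynomial $h$,
\begin{equation}\label{eq:crude}
\E|X(h,\psi)|^2\le C(H+1)\le C(\cD+1),
\end{equation}
and that $\{|X(h,\psi)|>\delta N\}$ is negligible. The next lemma is an integration by parts.

\begin{lemma}\label{lem:parts}
Let $\Phi$ be a real local polynomial which does not depend on $\eta_0$ or $\eta_{e_i}$, with $\nu[\Phi^2]\le\epsilon$ for some fixed $\epsilon>0$. Let $X=X((\xi_0-\xi_{e_i})\Phi,\psi)$, where $|\psi_x|\le1$. Suppose that $Z\colon\Omega_N\to\mathbb C$ satisfies $|Z|\le CN$ and $|\nabla_eZ|\le\kappa\le1$ on all nearest-neighbour edges. Then
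\[
N\,|\E[ZX]|\le C_0\sqrt{\epsilon\cD}\,\big(\E|Z|^2+1\big)^{1/2}+CN^2\kappa .
\]
\end{lemma}

\begin{proof}
Write $\Phi_x=\tau_x\Phi$, and let $\nabla_x$ and the superscript $x$ refer to the exchange across $\{x,x+e_i\}$. This exchange preserves $\pi$ and $\Phi_x$, so
\[
N\,\E[ZX]=-\frac12\sum_x\psi_x\,\pi\big[(\xi_x-\xi_{x+e_i})\Phi_x\,(Z\nabla_xf+f^x\nabla_xZ)\big].
\]
The terms containing $\nabla_xZ$ contribute at most $CN^2\kappa$. For the others, write $\nabla_xf=(\sqrt f+\sqrt{f^x})\nabla_x\sqrt f$ and apply the Cauchy--Schwarz inequality. Since $\pi[\Phi_x^2|Z|^2f^x]\le2\E[\Phi_x^2(|Z|^2+1)]$, we obtain the bound
\[
C_0\sqrt\cD\;\E\Big[(|Z|^2+1)\,N^{-2}\sum_x\Phi_x^2\Big]^{1/2}.
\]
As $\Phi^2-\nu[\Phi^2]$ is a local polynomial, we have $N^{-2}\sum_x\Phi_x^2\le2\epsilon$ outside a negligible event. This gives the result.
\end{proof}

For nonlinear polynomials, the factor in front of $\cD$ in \eqref{eq:crude} can be made arbitrarily small. This is a form of the Boltzmann--Gibbs principle~\cite{KL}.

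\begin{lemma}\label{lem:BG}
Let $r$ be a nonlinear local polynomial and let $|\psi_x|\le1$. For every $\delta>0$, we have $\E|X(r,\psi)|^2\le\delta\cD+C$.
\end{lemma}

\begin{proof}
We may assume that $r=\xi_A$ with $|A|\ge2$. Choose $M$ sets $A_j$ of the same size as $A$, no two of which are translates, and put $h=M^{-1}\sum_j\xi_{A_j}$. By Lemma~\ref{lem:moment} and \eqref{eq:LSI}, we have $\E|X(h,\psi)|^2\le C_0(\cD+1)/M$.

Each $A_j$ can be reached from $A$ by nearest-neighbour moves. Hence $r-h$ is a finite linear combination of shifts of polynomials $(\xi_0-\xi_{e_i})\xi_B$ with $0,e_i\notin B$. Let $X$ be the sum corresponding to one of them. Lemma~\ref{lem:parts} with $Z=\overline X$ and $\kappa=C/N$ gives
\[
\E|X|^2\le CN^{-1}\sqrt\cD\,\big(\E|X|^2+1\big)^{1/2}+C,
\]
so that $\E|X|^2\le C(N^{-2}\cD+1)$. We conclude by taking $M$, and then $N$, large.
\end{proof}

\section{Entropy on the centre}\label{sec:centre}

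For $k\in\Z^2$, define the Fourier mode
\[
Y_k=\frac1N\sum_{x\in\T_N}\e^{-2\pi\ii k\cdot x/N}\xi_x,\qquad y_k=\E|Y_k|^2 .
\]
Note that $Y_0=0$. By Lemma~\ref{lem:moment} and \eqref{eq:LSI},
\begin{equation}\label{eq:yk}
y_k\le C_0(H+1)\le C_0(\cD+1).
\end{equation}
In this section, we prove a converse bound.

\begin{proposition}\label{pro:twoscale}
For every $\delta>0$, there are constants $K$ and $C$ such that all $\alpha$-tame measures satisfy
\[
H\le\delta\cD+C\Big(1+\sum_{0<|k|_\infty\le K}y_k\Big).
\]
\end{proposition}

Fix $J\ge2$, and divide $\T_N$ into $J^2$ rectangles $Q$ with side lengths $\lfloor N/J\rfloor$ or $\lceil N/J\rceil$. Let $\mathbf n=(n_Q)$ be the vector of their particle counts. Omitting the count in one rectangle $Q_0$, we view $\mathbf n$ as a point of $\Z^d$, where $d=J^2-1\ge3$. Let $\bar\mu$ and $\bar\pi$ be its laws under $\mu$ and $\pi$. Put
\[
Z_Q=\frac{n_Q-\rho_N|Q|}{N},\qquad|Z|^2=\sum_QZ_Q^2 .
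\]
The centre mentioned in the introduction is the region where $|Z|$ is bounded.

\begin{lemma}\label{lem:counts}
The relative entropy of $\bar\mu$ with respect to $\bar\pi$ is at most
\[
\frac d2\log\big(1+\cD+\E|Z|^2\big)+C\big(1+\E|Z|^2\big).
\]
\end{lemma}

\begin{proof}
Call $\mathbf n$ \emph{regular} if $|n_Q/|Q|-\rho|\le\rho_0$ for all $Q$. By Lemma~\ref{lem:moment}, it is a negligible event that $\mathbf n$ or one of its neighbours is not regular.

Fix $Q\ne Q_0$, and let $\mathbf n'$ be obtained from $\mathbf n$ by moving one particle from $Q_0$ to $Q$. Suppose that $\mathbf n$ is regular. Since $\bar\pi$ is multivariate hypergeometric,
\[
\frac{\bar\pi(\mathbf n')}{\bar\pi(\mathbf n)}=\frac{(|Q|-n_Q)\,n_{Q_0}}{(n_Q+1)(|Q_0|-n_{Q_0}+1)}=1+O\Big(\frac{1+|Z|}{N}\Big).
\]
Let $\bar f=\bar\mu/\bar\pi$. Sample a configuration from $\pi(\cdot\mid\mathbf n)$, and move a uniform particle of $Q_0$ to a uniform empty site of $Q$. The result has law $\pi(\cdot\mid\mathbf n')$. The triangle inequality in $L^2$ therefore gives
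\[
\Big(\sqrt{\bar f(\mathbf n')}-\sqrt{\bar f(\mathbf n)}\Big)^2\le CN^{-4}\sum_{x,y\in\T_N}\pi\big[(\nabla_{xy}\sqrt f)^2\,\big|\,\mathbf n\big].
\]
We combine the last two displays with the inequality
\[
\Big(\sqrt{\bar\mu(\mathbf n')}-\sqrt{\bar\mu(\mathbf n)}\Big)^2\le2\bar\pi(\mathbf n')\Big(\sqrt{\bar f(\mathbf n')}-\sqrt{\bar f(\mathbf n)}\Big)^2+2\bar\mu(\mathbf n)\Big(\sqrt{\bar\pi(\mathbf n')/\bar\pi(\mathbf n)}-1\Big)^2 .
\]
When $\mathbf n$ is not regular, we bound the left-hand side by $\bar\mu(\mathbf n)+\bar\mu(\mathbf n')$, and these terms have an exponentially small sum. Using \eqref{eq:paths}, we find that the energy of $\sqrt{\bar\mu}$ on $\Z^d$ is at most $CN^{-2}(1+\cD+\E|Z|^2)$. Jensen's inequality and \ref{S3} now give
\[
\sum\bar\mu\log\bar\mu\le\frac d2\log\big\|\sqrt{\bar\mu}\big\|_{2d/(d-2)}^2\le\frac d2\log\big(1+\cD+\E|Z|^2\big)-d\log N+C .
\]
Finally, Stirling's formula shows that
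\begin{equation}\label{eq:Stirling}
\bar\pi(\mathbf n)\ge cN^{-d}\e^{-C|Z|^2}
\end{equation}
on the support of $\bar\pi$. Thus $-\sum\bar\mu\log\bar\pi\le d\log N+C(1+\E|Z|^2)$, and the terms $d\log N$ cancel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:twoscale}]
By the chain rule, $H$ is the sum of the relative entropy in Lemma~\ref{lem:counts} and the conditional relative entropy given $\mathbf n$. Given $\mathbf n$, the measure $\pi$ is the product of the measures $\pi_{Q,n_Q}$. By \eqref{eq:blockLSI} and tensorisation, the regular vectors contribute at most $C_0J^{-2}\cD$ to the conditional entropy. The other vectors contribute $o(1)$. Choosing $J$ large, we obtain
\begin{equation}\label{eq:HZ}
H\le\frac\delta2\cD+C_1\big(1+\E|Z|^2\big)
\end{equation}
for some $C_1=C_1(\delta)$.

We have $Z_Q=\sqrt\chi\,X(\xi_0,\mathbf 1_Q)$. Expand $\mathbf 1_Q$ in its discrete Fourier series. The frequencies with $|k|_\infty\le K$ give a linear combination of the $Y_k$ with bounded coefficients. The remainder $\psi$ is bounded, and satisfies $N^{-2}\sum_x|\psi_x|^2\le C_0/K$. By Lemma~\ref{lem:moment},
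\[
\E|Z|^2\le C\sum_{0<|k|_\infty\le K}y_k+\frac{C_0J^2}{K}(H+1).
\]
We insert this into \eqref{eq:HZ}, and take $K\ge2C_0C_1J^2$ to absorb the last term.
\end{proof}

\section{Evolution of the Fourier modes}\label{sec:modes}

We now use the correctors to obtain approximately closed equations for the modes. For $k\in\cK$, put $\lambda_k=4\pi^2D(k)$.

\begin{proposition}\label{pro:modes}
Let $k\in\Z^2\setminus\{0\}$ and $\alpha,\delta>0$. There is a function $V_k\colon\Omega_N\to\R$ with
\begin{equation}\label{eq:Vgrad}
|\nabla_{xy}V_k|\le CN^{-2}(|Y_k|+1)\qquad\text{whenever }s(y-x)>0,
\end{equation}
such that all $\alpha$-tame measures satisfy $|\E V_k|\le C(H+1)/N$, as well as
\begin{align*}
\big|N^2\E[L(|Y_k|^2+V_k)]+2\lambda_ky_k\big|&\le\delta\cD+C&&\text{if }k\in\cK,\\
\big|N^2\E[LV_k]-y_k\big|&\le\delta\cD+C&&\text{if }k\notin\cK.
\end{align*}
\end{proposition}

\begin{proof}
Write $Y=Y_k$, and let $\hat h=X(h,\psi)$ with $\psi_x=\e^{-2\pi\ii k\cdot x/N}$. Then $L\hat h=\widehat{Lh}$ and $\widehat{\tau_vh}=\e^{2\pi\ii k\cdot v/N}\hat h$. We call a random variable \emph{small} if, for every $\delta'>0$, its expectation is at most $\delta'\cD+C(\delta')$ in absolute value. By \eqref{eq:yk}, the variable $N^{-1}|Y|^2$ is small. If $r$ is a nonlinear local polynomial and $\E|Z|^2\le C(\cD+1)$, then $\hat rZ$ is small, by Lemma~\ref{lem:BG} and the Cauchy--Schwarz inequality.

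We first compute $LY$. By \eqref{eq:dual}, we have $L\xi_0=\sum_z\big(q(z)(\xi_z-\xi_0)+\sqrt\chi\,a(z)\xi_0\xi_z\big)$. As $\xi_0\xi_{-z}=\tau_{-z}(\xi_0\xi_z)$, this gives
\begin{equation}\label{eq:LYexact}
LY=\sum_zq(z)\big(\e^{2\pi\ii k\cdot z/N}-1\big)Y+\frac{\sqrt\chi}{2}\sum_za(z)\big(1-\e^{-2\pi\ii k\cdot z/N}\big)\widehat{\xi_0\xi_z}.
\end{equation}
Expanding the exponentials, we find a nonlinear local polynomial $r$ such that
\[
LY=-\Big(\frac{2\pi\ii(1-2\rho_N)\,k\cdot b}{N}+\frac{4\pi^2\sigma(k)}{N^2}+O(N^{-3})\Big)Y+\frac{2\pi\ii}{N}\hat w_k+\frac{\hat r}{N^2}.
\]
In particular, $\E|NLY|^2\le C(\cD+1)$ by \eqref{eq:crude}. Recall the product rule
\[
L(FG)=FLG+GLF+\sum_{\{x,y\}}c_{xy}\nabla_{xy}F\,\nabla_{xy}G .
\]
Since $|\nabla_{xy}Y|\le CN^{-2}$ whenever $s(y-x)>0$, it yields
\begin{equation}\label{eq:LY2}
N^2L|Y|^2=-8\pi^2\sigma(k)|Y|^2-4\pi N\im(\overline Y\hat w_k)+\text{small}.
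\end{equation}

Next, we choose the corrector. Fix $\epsilon>0$, and let $u=u_j$ be given by Proposition~\ref{pro:correctors} at the limiting density $\rho$, with $j$ large. Fix real coefficients $g_A$ such that the nonlinear polynomial $g=\sum g_A\xi_A$ has $[g]=u$. By \eqref{eq:form}, replacing $\rho$ with $\rho_N$ changes $\fL u-\mathbf 1_{\{k\in\cK\}}w_k$ by a combination of fixed neutral functions with coefficients $o(1)$. Hence, at density $\rho_N$, we have
\[
\fL u-\mathbf 1_{\{k\in\cK\}}w_k=\dv\vartheta
\]
for a flow $\vartheta$ with $\|\vartheta\|_2^2\le\epsilon$, supported on a set of edges which does not depend on $N$. We may also assume that $d_N=\ang{w_k,u}$ satisfies
\begin{equation}\label{eq:dN}
|\sigma(k)-d_N-D(k)|\le\epsilon\ \text{ if }k\in\cK,\qquad|d_N-1|\le\epsilon\ \text{ if }k\notin\cK.
\end{equation}

Put $\Phi_i=\sum_B\vartheta(i,B)\xi_B$, so that $\nu[\Phi_i^2]\le\epsilon$ and $\big[\sum_i(\xi_0-\xi_{e_i})\Phi_i\big]=\dv\vartheta$. A nonlinear polynomial $h$ with $[h]=0$ is a finite sum of terms $\tau_vr-r$ with $r$ nonlinear. Reading off the linear part of $Lg$ from \eqref{eq:dual}, we get
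\[
Lg=\sqrt\chi\sum_{\{x,y\}}g_{\{x,y\}}a(y-x)(\xi_y-\xi_x)+\mathbf 1_{\{k\in\cK\}}w_k+\sum_i(\xi_0-\xi_{e_i})\Phi_i+\sum_l(\tau_{v_l}r_l-r_l),
\]
where the $r_l$ are finitely many nonlinear local polynomials. Let $X_i=X((\xi_0-\xi_{e_i})\Phi_i,\psi)$. Then, for some nonlinear local polynomial $r'$,
\[
NL\hat g=\big(2\pi\ii\,d_N+O(N^{-1})\big)Y+\mathbf 1_{\{k\in\cK\}}N\hat w_k+N(X_1+X_2)+\widehat{r'}.
\]

Let $G=\im(\overline Y\hat g)$. The variables $\overline Y\,\widehat{r'}$ and $\hat g\,NL\overline Y$ are small. Since $|\nabla_{xy}\hat g|\le C/N$, the last term in the product rule for $NLG$ is bounded. Therefore,
\begin{equation}\label{eq:LG}
NLG=2\pi d_N|Y|^2+\mathbf 1_{\{k\in\cK\}}N\im(\overline Y\hat w_k)+N\im\big(\overline Y(X_1+X_2)\big)+\text{small}.
\end{equation}
Lemma~\ref{lem:parts} with $\kappa=CN^{-2}$, together with \eqref{eq:yk}, gives
\begin{equation}\label{eq:YX}
N\,|\E[\overline YX_i]|\le C_0\sqrt\epsilon\,\cD+C .
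\end{equation}

We take $V_k=4\pi G/N$ if $k\in\cK$, and $V_k=G/(2\pi N)$ otherwise. In the first case, the terms containing $\hat w_k$ in \eqref{eq:LY2} and \eqref{eq:LG} cancel, and the coefficient of $|Y|^2$ is $-8\pi^2(\sigma(k)-d_N)$. In the second case, we use \eqref{eq:LG} alone. By \eqref{eq:yk}, \eqref{eq:dN} and \eqref{eq:YX}, the required estimates hold once $\epsilon$ is small enough. Finally, \eqref{eq:Vgrad} follows from $|\hat g|\le CN$, and the bound on $\E V_k$ follows from \eqref{eq:crude}.
\end{proof}

For the rest of the paper, we measure time in units of $N^2$. Consider the conditioned chain of Section~\ref{sec:conditioned}, on a time interval during which $\mu_t$ is $\alpha$-tame. Put $v_k=\E V_k$. Both $V_k$ and $|Y_k|^2$ satisfy \eqref{eq:Vgrad}, so for these functions the last term in \eqref{eq:Fprime} is at most $C\epsilon(y_k+1)$. Taking $\epsilon$ small and using \eqref{eq:yk}, we see that for every $\delta>0$ we can choose $V_k$ so that
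\begin{align}
|(y_k+v_k)'+2\lambda_ky_k|&\le\delta\cD+C(1+I)&&\text{if }k\in\cK,\label{eq:slow}\\
|v_k'-y_k|&\le\delta\cD+C(1+I)&&\text{if }k\notin\cK.\label{eq:fast}
\end{align}
The second estimate allows us to remove all modes outside $\cK$ from the entropy bound.

\begin{lemma}\label{lem:modified}
For every $M>0$, there are a finite set $\cK_0\subseteq\cK$, a constant $C_1$, and a function $\widetilde H$ of time with $|\widetilde H-H|\le C(H+1)/N$, such that
\[
\widetilde H'\le-\frac{c_0}{4}\cD-MH+C_1\sum_{k\in\cK_0}y_k+C(1+I).
\]
Here $c_0$ is the constant in \eqref{eq:Hprime}. The set $\cK_0$ and the constants do not depend on the initial law, on $t_*$ or on $B$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hprime} and Proposition~\ref{pro:twoscale} with $\delta=c_0/(2M)$, there are $K$ and $C_1$ such that
\[
H'\le-\frac{c_0}{2}\cD-MH+C_1\Big(1+\sum_{0<|k|_\infty\le K}y_k\Big)+2I .
\]
Let $\cK_0=\{k\in\cK\colon|k|_\infty\le K\}$. For each of the other modes in the sum, apply \eqref{eq:fast} with $\delta=c_0/(4C_1(2K+1)^2)$. We then take $\widetilde H=H-C_1\sum v_k$, where the sum runs over these other modes.
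\end{proof}

\section{Concluding arguments}\label{sec:conclusion}

When $\cK\neq\emptyset$, put $\lambda=4\pi^2D_*$. In the present units of time, we must show that mixing occurs at time $(1+o(1))\lambda^{-1}\log N$.

\subsection{The upper bound}

We do not condition the chain here, so $I=0$. By \eqref{eq:LSI} and \eqref{eq:Hprime}, we have $H'\le-cH$. In view of Pinsker's inequality, it suffices to find a time at which $H\le C$ for all initial states. The total variation distance is then below $\varepsilon$ after a further time $O(1)$.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Fix a small $\theta>0$ and let $t_0=\theta\log N$. By Lemma~\ref{lem:tame}, the estimates of Section~\ref{sec:modes} apply for all $t\ge t_0$.

Suppose first that $\cK=\emptyset$. For any $M$, Lemma~\ref{lem:modified} gives $\widetilde H'\le-M\widetilde H/2+C$. Since $\widetilde H(t_0)\le CN^2$, we have $H\le C$ at time $(\theta+4/M)\log N$. As $\theta$ and $M$ are arbitrary, the second claim of the theorem follows.

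Now suppose that $\cK\ne\emptyset$. Apply Lemma~\ref{lem:modified} with $M=4\lambda$, put $\beta=\theta/C_1$, and consider
\[
\Psi=\sum_{k\in\cK_0}(y_k+v_k)+\beta\widetilde H .
\]
Here $v_k$ is chosen so that \eqref{eq:slow} holds with $|\cK_0|\delta\le\beta c_0/4$. Let $\Psi_0=\sum_{\cK_0}y_k+\beta H$. Then $|\Psi-\Psi_0|\le C(\Psi_0+1)/N$, and
\[
\Psi'\le-(2\lambda-\theta)\Psi_0+C\le-2(\lambda-\theta)\Psi+C .
\]
Since $\Psi(t_0)\le CN^2$, we get $H\le C$ at time $t_0+(\lambda-\theta)^{-1}\log N$. Letting $\theta\to0$ finishes the proof.
\end{proof}

\subsection{The lower bound}

Assume that $\cK\ne\emptyset$. Let $\cK_*$ be the finite set of $k\in\cK$ with $\lambda_k=\lambda$, and fix $k_*\in\cK_*$. By Lemma~\ref{lem:D}, there is $\lambda'>\lambda$ such that $\lambda_k\ge\lambda'$ for all other $k\in\cK$. We start the chain from a density wave of small amplitude.

\begin{lemma}\label{lem:start}
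Let $\theta\in(0,1/2)$ and $\Theta=N^{1-\theta}$. Then $\pi(|Y_{k_*}|\ge\Theta)\ge\e^{-C\Theta^2}$.
\end{lemma}

\begin{proof}
Let $U$ consist of the $\lfloor N^2/2\rfloor$ sites at which $\cos(2\pi k_*\cdot x/N)$ is largest. The averages of this cosine over $U$ and over its complement differ by at least $c$. Condition $\pi$ on having $\lceil\rho_N|U|+C_2\Theta N\rceil$ particles in $U$. As in \eqref{eq:Stirling}, this event has probability at least $\e^{-C\Theta^2}$. If $C_2$ is a large constant, the conditional mean of $\re Y_{k_*}$ is at least $2\Theta$, while its conditional variance is bounded. The result follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix $\theta>0$ with $\theta<\min\{1/2,\lambda,(\lambda'-\lambda)/2\}$. Start the chain from $\pi$ conditioned on $\{|Y_{k_*}|\ge\Theta\}$, and set
\[
t_*=\frac{2-4\theta}{2\lambda+\theta}\log N,\qquad B=\Big\{\sum_{k\in\cK_*}|Y_k|^2\le N^\theta\Big\}.
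\]
By \eqref{eq:yk} for $\mu=\pi$, we have $\pi(B)\to1$. We claim that $\P(\eta(t_*)\in B)\to0$. By convexity, the worst-case total variation distance at time $t_*$ then tends to $1$, and letting $\theta\to0$ gives the lower bound.

Suppose instead that $\P(\eta(t_*)\in B)\ge c$ along a subsequence, and condition on this event. By Lemma~\ref{lem:start} and the stationarity of $\pi$, the conditional densities satisfy $f_t\le c^{-1}\e^{C\Theta^2}$ for all $t\le t_*$. In particular, they are $\theta$-tame, and $H(0)\le C\Theta^2$. Lemma~\ref{lem:conditioned} gives $\int_0^{t_*}I\,\mathrm dt\le C$.

Apply Lemma~\ref{lem:modified} with $M=4\lambda$. Enlarging $\cK_0$, we may assume that it contains $\cK_*$. Let $y_*$ and $y_\circ$ be the sums of $y_k$ over $\cK_*$ and $\cK_0\setminus\cK_*$, respectively, and define $v_*$ and $v_\circ$ in the same way. We have $y_*(0)\ge\Theta^2$, while $y_\circ(0)\le C\Theta^2$ by \eqref{eq:yk}. We can therefore choose constants $\beta_1\in(0,1)$ and $0<\beta\le\theta\beta_1/C_1$ such that
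\[
\Psi=(y_*+v_*)-\beta_1(y_\circ+v_\circ)-\beta\widetilde H
\]
satisfies $\Psi(0)\ge\Theta^2/2$ for large $N$. Here we take $|\cK_0|\delta\le\beta c_0/4$ in \eqref{eq:slow}. The choice of $\delta$ affects $\Psi$ only through terms of size $C(H+1)/N$, so it can be made last.

By \eqref{eq:slow} and Lemma~\ref{lem:modified},
\begin{align*}
\Psi'&\ge-(2\lambda+\theta)y_*+(2\lambda'-\theta)\beta_1y_\circ+4\lambda\beta H-C(1+I)\\
&\ge-(2\lambda+\theta)\Psi-C(1+I).
\end{align*}
In the second line, the terms of size $C(H+1)/N$ are absorbed by the surplus $(2\lambda-\theta)\beta H$. Gr\"onwall's inequality now gives
\[
\Psi(t_*)\ge\tfrac12\Theta^2\e^{-(2\lambda+\theta)t_*}-C=\tfrac12N^{2\theta}-C .
\]
On the other hand, $\mu_{t_*}$ is supported on $B$, so $\Psi(t_*)\le y_*(t_*)+1\le N^\theta+1$. This contradiction proves the claim.
\end{proof}

\subsection{Asymmetry along the drift}

In the setting of Theorem~\ref{thm:axis}, the modes in $\cK$ are exact eigenfunctions, and no corrector is needed for them.

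\begin{proof}[Proof of Theorem~\ref{thm:axis}]
For $k\in\cK$, we have $k\cdot z=0$ whenever $a(z)\ne0$. Hence $D(k)=\sigma(k)$ by Lemma~\ref{lem:D}, and \eqref{eq:LYexact} becomes $N^2LY_k=-\gamma_kY_k$ with
\[
\gamma_k=N^2\sum_zs(z)\big(1-\cos(2\pi k\cdot z/N)\big)=\lambda_k+O(N^{-2}).
\]
The product rule gives $y_k'=-2\gamma_ky_k+O(1)$. Thus, from any initial state $\eta$, the variable $Y_k(\eta(t))$ has mean $\e^{-\gamma_kt}Y_k(\eta)$ and bounded variance.

For the lower bound, we use Wilson's method~\cite{Wil}. Place the particles on the sites where $\cos(2\pi k_*\cdot x/N)$ is largest, so that $|Y_{k_*}(\eta)|\ge cN$. At time $\lambda^{-1}\log N-u$, the mean of $Y_{k_*}$ has modulus at least $c\,\e^{\lambda u}$. Since $\pi[|Y_{k_*}|^2]\le C$, Chebyshev's inequality shows that the total variation distance exceeds $\varepsilon$ when $u$ is a large constant.

For the upper bound, apply Lemma~\ref{lem:modified} with $M=8\lambda$ from time $t_0=(2\lambda)^{-1}\log N$ onwards. This is permitted by Lemma~\ref{lem:tame}. For $t_0\le t\le\lambda^{-1}\log N$, we obtain
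\[
\widetilde H'\le-4\lambda\widetilde H+CN^2\e^{-2\lambda t}+C,
\]
and therefore $\widetilde H(t)\le CN^2\e^{-4\lambda(t-t_0)}+CN^2\e^{-2\lambda t}+C$. Hence $H\le C$ at time $\lambda^{-1}\log N$, and the chain mixes after a further time $O(1)$.
\end{proof}

\end{document}
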